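\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\FO}{\textnormal{\textsc{FO}}\xspace}
\newcommand{\MSO}{\textnormal{\textsc{MSO}}\xspace}
\newcommand{\WMSO}{\textnormal{\textsc{WMSO}}\xspace}
\newcommand{\GTA}{\textnormal{\textsc{GTA}}\xspace}
\newcommand{\PHTA}{\textnormal{\textsc{HTA}}$_\pm$\xspace}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Dash}{\mathrm{Dash}}
\newcommand{\Wait}{\mathrm{Wait}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\tp}{\mathrm{type}}

\title{Deciding first-order definability over infinite trees,\\ up to four priorities}
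\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-Order Logic (\FO) with the ancestor relation was recently characterised,
over infinite trees, by two classes of polarised hesitant tree automata. We
make this characterisation effective. We prove that it is decidable whether a
given polarised hesitant automaton recognises an \FO-definable language, and
that the same holds for every nondeterministic parity tree automaton with
priorities in $\{0,1,2,3\}$. This settles the \FO-definability problem for all
B\"uchi and coB\"uchi languages of infinite trees, and in particular for Weak
\MSO. The main step is an algorithm that decides whether two existential monadic
sentences can be separated in \FO. It computes a greatest fixpoint on top of
Henckell's theorem for finite words. For arbitrary regular languages of infinite
trees, we reduce the problem to Weak \MSO definability, but we do not decide it.
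\end{abstract}

\section{Introduction}

A characterisation of a logic is \emph{effective} when it comes with a test:
given a specification in a richer formalism, one can find out whether the logic
is able to express it. Over words, \emph{First-Order Logic} (\FO) has had such a
characterisation since the work of Sch\"utzenberger, McNaughton, and
Papert~\cite{Sch65,MP71}. A theorem of Henckell~\cite{Hen88,Alm99,PZ16} even
solves the \emph{separation problem}, which asks whether some \FO sentence holds
throughout one regular language and fails throughout another.

For trees, the corresponding \emph{definability problem} goes back to
Thomas~\cite{Tho84}. It has been solved for finite trees when \FO sees only the
child relation~\cite{BS09}. Once the ancestor relation is available, the known
characterisations are not effective. The most recent ones are due to
Benerecetti, Della Monica, Matteo, Mogavero, and Puppis~\cite{BDMMP26a}. They
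show that, over unranked unordered infinite trees, \FO is captured by two kinds
of \emph{Polarised Hesitant Tree Automata} (\PHTA): the two-way linear ones and
the counter-free visible ones. This identifies the class of \FO languages but
gives no test for it. An automaton that is not counter-free, or not visible, may
still be equivalent to one that is. Searching for such an automaton can confirm
definability, but can never refute it.

In this work, we supply a test. Our main result
(Theorem~\ref{thm:main}) is the following.
\begin{quote}
\emph{It is decidable whether a nondeterministic parity tree automaton with
priorities in $\{0,1,2,3\}$ recognises an \FO-definable language.}
\end{quote}
Since \FO is closed under negation, the result also applies to the complements
of these languages. It covers every class of one-way automata considered
in~\cite{BDMMP26a}, all alternating B\"uchi and coB\"uchi automata, and all
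sentences of \emph{Weak Monadic Second-Order Logic} (\WMSO). For an input \PHTA,
the procedure runs in triply exponential time. We do not obtain decidability for
arbitrarily many priorities, nor for definability among finite trees.

The proof passes through \emph{narrow automata}. These are nondeterministic
B\"uchi automata in which every node has at most one child in a rejecting state.
They recognise all \PHTA languages, and so all \FO languages and their
complements. Their useful feature is that each eventuality is fulfilled along a
single finite path. Hence one can glue infinitely many finite paths together,
each serving a pending eventuality, and still get an accepting run. Moreover, if
corresponding paths of two such gluings are \FO-equivalent as words, then the
resulting trees are \FO-equivalent, with no loss of quantifier rank. Separation
of narrow languages therefore becomes a greatest fixpoint of separation problems
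on words. This construction is not available on finite trees, where the gluing
has to stop. The second half of the proof turns a parity automaton into narrow
automata for its language and for the complement, or else discovers that the
language is not \FO-definable. Figure~\ref{fig:plan} summarises the argument.

\begin{figure}[t]
\centering
\begin{tikzpicture}[
  box/.style={draw,rounded corners=2pt,align=center,font=\small,
              minimum height=1cm,minimum width=3cm,inner sep=4pt},
  lab/.style={font=\scriptsize}]
\node[box] (par) at (0,0.9) {Parity automata,\\ priorities $0,\dots,3$};
\node[box] (hta) at (0,-0.9) {Polarised hesitant\\ automata};
\node[box] (nar) at (5.6,0) {Narrow automata for\\ $L$ and its complement};
\node[box] (wrd) at (11,0) {\FO separation\\ on finite words};
\draw[->] (par) -- node[lab,above=3pt] {Prop.~\ref{prop:narrowing}} (nar);
\draw[->] (hta) -- node[lab,below=3pt] {Prop.~\ref{prop:phta}} (nar);
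\draw[->] (nar) -- node[lab,above] {Thm.~\ref{thm:sep}} (wrd);
\end{tikzpicture}
\caption{The reductions used to decide whether a language $L$ is \FO-definable.}
\label{fig:plan}
\end{figure}

\paragraph{Related work.}
The closest work is~\cite{BDMMP26a}, whose characterisation we use as an
ingredient. Its authors later decided the common fragment of LTL and CTL with
past~\cite{BDMMP26b}. That result concerns another target logic, and it leaves
\FO definability of branching-time specifications open. For finite trees, wreath
products give a non-effective description of \FO~\cite{BSW12}, and
Blumensath~\cite{Blu24} found decidable conditions that are either necessary or
sufficient. Over infinite trees, effective results are known for other targets,
such as the temporal logic EF~\cite{BI09}, deterministic and game
automata~\cite{CS21}, and \WMSO when the input is a B\"uchi
automaton~\cite{CKLV13}.

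We borrow several techniques. Lemma~\ref{lem:tokens} combines the breakpoint
construction~\cite{MH84} with the familiar device of ordering threads by age.
The iteration of Section~\ref{sec:parity} is a one-path variant of Rabin's
separation argument for B\"uchi automata~\cite{Rab70}. Reducing definability to
boundedness follows~\cite{CL08,CKLV13}, and steering a play by a positional
strategy in a product game is the idea behind the guidable automata
of~\cite{CL08}. The congruence in Lemma~\ref{lem:candidate} is a syntactic
congruence for infinite trees in the spirit of~\cite{Blu20}.

\paragraph{Organisation.}
Section~\ref{sec:prelim} fixes the notation and states the results that we
import. Section~\ref{sec:narrow} introduces narrow automata.
Section~\ref{sec:sep} solves their separation problem and derives the test for
\PHTA. Section~\ref{sec:parity} extends the test to parity automata with four
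priorities. Section~\ref{sec:discussion} treats other kinds of trees and the
questions that remain open.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Words and trees.}
Alphabets are finite, and words are finite and non-empty. As in~\cite{BDMMP26a},
\emph{trees} are labelled, unordered, and leafless: every node has finitely many
children, and at least one. We write $\varepsilon$ for the root, $t(v)$ for the
label of a node $v$ of $t$, and $t_v$ for the subtree rooted at $v$. Finite
trees occur only as building blocks.

\paragraph{Logics.}
Formulae may test labels and use the ancestor order, which on words is the order
of positions. A tree language is \emph{regular} if it is definable in Monadic
Second-Order Logic (\MSO). Validity of \MSO sentences over trees is
decidable~\cite{Rab69}. We write $x\equiv_n y$ if two structures satisfy the
same \FO sentences of quantifier rank at most $n$. Equivalently, Duplicator wins
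the $n$-round Ehrenfeucht--Fra\"iss\'e game on them. The relation $\equiv_n$ has
finitely many classes, each of which is \FO-definable.

A finite family $(L_i)_{i\in I}$ of languages is \emph{confusable} if, for every
$n$, one can choose pairwise $\equiv_n$-equivalent elements $x_i\in L_i$. Two
languages are \emph{\FO-separable} if some \FO-definable language contains the
first and is disjoint from the second. This happens exactly when they are not
confusable. A language is \FO-definable exactly when it is \FO-separable from
its complement.

\begin{thm}[\cite{Hen88,PZ16}]\label{thm:henckell}
Given a morphism $\alpha\colon A^+\to S$ onto a finite semigroup, one can
compute, in time exponential in $|S|$, the sets $T\subseteq S$ such that, for
every $n$, some $\equiv_n$-class $K$ satisfies $T\subseteq\alpha(K)$.
\end{thm}

If $\alpha$ recognises word languages $W_1,\dots,W_k$, then these are confusable
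iff one of the computed sets meets every $\alpha(W_i)$. So confusability of
regular word languages is decidable.

\paragraph{Parity tree automata.}
A (nondeterministic) \emph{parity automaton} $\cU$ consists of a finite set $Q$
of states, an initial state $q_I$, a priority map $\Omega\colon Q\to\mathbb N$,
a threshold $\theta\ge2$, and a set
$\Delta\subseteq Q\times\Sigma\times\{0,\dots,\theta\}^Q$ of transitions. A
\emph{position} in a tree $t$ is a pair $(v,q)$ of a node and a state, and its
priority is $\Omega(q)$. A \emph{move} at $(v,q)$ is a map $f$ from the children
of $v$ to $Q$ such that
\[
  \bigl(q,\;t(v),\;p\mapsto\min(\theta,|f^{-1}(p)|)\bigr)\in\Delta .
\]
A \emph{run} is a labelling $\rho$ of the nodes by states whose restriction to
the children of each node $v$ is a move at $(v,\rho(v))$. It is \emph{accepting}
if, on every infinite path, the largest priority seen infinitely often is even.
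Let $L_q(\cU)$, or simply $L_q$, be the set of trees with an accepting run that
has $q$ at the root, and let $L(\cU)=L_{q_I}$. A set of initial states can
always be replaced by one fresh state. These automata recognise exactly the
regular languages, with effective translations~\cite{Wal02}. A \emph{B\"uchi
automaton} uses only the priorities $1$ (\emph{rejecting}) and $2$
(\emph{accepting}).

In the \emph{acceptance game}, Automaton chooses a move $f$ at the current
position, and loses if there is none. Pathfinder then chooses a child $w$, and
the play continues from $(w,f(w))$. Automaton wins the infinite plays that
satisfy the parity condition. We have $t_v\in L_q$ iff Automaton wins from
$(v,q)$. We use positional determinacy of parity games~\cite{EJ91}. We also use
that a player who wins a finite game with a Rabin objective has a positional
winning strategy~\cite{Kla94}.

\paragraph{Polarised hesitant tree automata.}
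A \emph{Graded Tree Automaton} (\GTA) is an alternating B\"uchi automaton whose
transitions $\delta(q,a)$ are positive Boolean combinations of atoms
$(\Diamond_k,p)$ and $(\Box_k,p)$. These ask that $p$ be sent to at least $k$
children and to all but at most $k-1$ children, respectively. An \PHTA is a \GTA
whose states are partitioned into ordered components, such that no transition
leads to a higher component. Each component is of one of three kinds.
\begin{itemize}
\item A \emph{transient} component has no transition into itself.
\item An \emph{existential} component consists of rejecting states. Each clause
  in the disjunctive normal form of its transitions has at most one atom from
  the component, and this atom has the form $(\Diamond_1,p)$.
\item A \emph{universal} component consists of accepting states and satisfies
  the dual condition.
\end{itemize}
Thus a run is accepting iff none of its branches stays forever in an existential
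component. We do not need the definitions of the two subclasses below.

\begin{thm}[{\cite[Sections 5 and 7]{BDMMP26a}}]\label{thm:source}
Counter-free visible \PHTA, two-way linear \PHTA, and \FO define the same tree
languages. In particular, every \FO language is recognised by an \PHTA.
Moreover, the dual of an \PHTA is an \PHTA that recognises the complement.
\end{thm}

\paragraph{Boundedness.}
The last result is needed only in Section~\ref{sec:parity}. A \emph{tree
structure} is a connected acyclic graph, possibly infinite, with unary
predicates and constants. A formula $\psi(X,x)$ that is positive in the set
variable $X$ defines stages $\psi^0=\emptyset$ and
$\psi^{i+1}=\{x : \psi(\psi^i,x)\}$.

\begin{thm}[\cite{BOW14}]\label{thm:bow}
Given an \MSO formula $\psi(X,x)$ positive in $X$, it is decidable whether there
is $N\in\mathbb N$ such that $\psi^N=\psi^{N+1}$ in all tree structures.
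\end{thm}

\section{Narrow tree automata}\label{sec:narrow}

\begin{defi}
A B\"uchi automaton is \emph{narrow} if each of its moves assigns a rejecting
state to at most one child. A language is \emph{narrow} if such an automaton
recognises it.
\end{defi}

The rejecting nodes of a run of a narrow automaton form disjoint paths, and the
run is accepting iff all these paths are finite.

We shall twice need to schedule several eventualities fairly. Let $A$ be a
finite linearly ordered set, and let $g$ be a partial map from $A$ to a finite
set $A'$. The order \emph{induced} on $A'$ first lists the image of $g$,
according to least preimages, and then the other elements in some fixed order.
The \emph{rank} of an element is its place in its list, starting from $1$.

\begin{lem}\label{lem:order}
For every $a$ in the domain of $g$, we have $\rk(g(a))\le\rk(a)$. The inequality
is strict if the first element of $A$ is outside the domain of $g$.
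\end{lem}

\begin{proof}
The elements of $A'$ up to and including $g(a)$ have distinct least preimages.
These preimages lie in the domain of $g$, and none of them comes after $a$.
\end{proof}

It is convenient to describe automata by the certificates that they guess. A
\emph{token system} has finite sets of \emph{tokens} and \emph{annotations}, a
subset of initial annotations, and a \emph{local condition}. An annotation says,
possibly among other things, which tokens are present at a node. It also says
which of them are \emph{successors} of which tokens present at the parent. The
local condition constrains the letter of a node, its annotation, and the
multiplicities of the annotations of its children up to a fixed threshold. Any
\MSO property of the finite annotated set of children has this form, for a
computable threshold.

The system accepts a tree if the tree can be annotated so that the root has an
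initial annotation, the local condition holds everywhere, and there is no
infinite chain of successive tokens. The system is \emph{single-threaded} if the
local condition gives every token at most one successor in total.

\begin{lem}\label{lem:tokens}
Every token system can be effectively turned into an equivalent B\"uchi
automaton, and every single-threaded one into an equivalent narrow automaton.
\end{lem}

\begin{proof}
In both cases, the automaton guesses the annotation and checks the local
condition. In the general case, it also maintains a set $O$ of tokens at each
node, and the node is accepting when $O$ is empty. If $O$ is empty, each child
starts again with all of its tokens. Otherwise, each child inherits the
successors of the tokens in $O$. By K\"onig's lemma, a path has finitely many
accepting nodes iff it carries an infinite chain.

In the single-threaded case, the automaton maintains a linear order on the
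tokens at each node instead. The order at a child $w$ is induced by the partial
map that sends a token of the parent to its successor at $w$. The child $w$ is
rejecting iff the first token of the parent has its successor at $w$. At most
one child is rejecting, so the automaton is narrow. If a path is eventually
rejecting, then its first tokens eventually form an infinite chain. Conversely,
consider an infinite chain. By Lemma~\ref{lem:order}, the rank never increases
along it, and it decreases whenever the chain enters an accepting node. So the
path that carries the chain has finitely many accepting nodes.
\end{proof}

\begin{prop}\label{prop:phta}
Every \GTA can be effectively turned into an equivalent B\"uchi automaton, and
every \PHTA into an equivalent narrow automaton. In particular, every \FO
language is narrow.
\end{prop}

\begin{proof}
By positional determinacy, a \GTA accepts $t$ iff the following choices can be
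made. Each node $v$ has a set of \emph{active} states, which contains the
initial state if $v$ is the root. Each state $q$ active at $v$ sends some states
to the children of $v$, where they are active, in a way that satisfies
$\delta(q,t(v))$. Finally, every infinite sequence of states, each sent by the
previous one, contains infinitely many accepting states. Take the active
rejecting states as tokens, and the rejecting states that they send as their
successors. This is a token system.

For an \PHTA, take as tokens the active states of existential components. The
successors of a token are the states of its own component that it sends. The
absence of infinite chains is again the acceptance condition. The states sent by
a token satisfy some clause of its transition, and this clause needs at most one
state of the same component, at one child. Discarding the other states of that
component does no harm, so we may require the system to be single-threaded. Now
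apply Lemma~\ref{lem:tokens}. The last claim follows from
Theorem~\ref{thm:source}.
\end{proof}

\section{First-order separation of narrow languages}\label{sec:sep}

Throughout this section, we fix a narrow automaton with states $Q$, accepting
states $F$, and threshold $\theta$, and we put $\kappa=\theta\,|Q|$. Let $\cC$
be the family of non-empty sets $P\subseteq Q$ such that $(L_p)_{p\in P}$ is
confusable. Our aim is to compute $\cC$.

\subsection{A fixpoint over word languages}

Let $\cP$ be a family of non-empty subsets of $Q$. A \emph{$\cP$-letter} is a
pair $\ell=(a,\mu)$, where $a\in\Sigma$ and
$\mu\colon\cP\to\{0,\dots,\kappa\}$. It describes an $a$-labelled node on a
path. Besides its child on the path, this node has $\mu(R)$ further children for
each $R\in\cP$, which we call \emph{ports of type $R$}.

A \emph{step} from $p$ to $p'$ on $\ell$ assigns to each port a state belonging
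to its type, so that these states, together with $p'$ for the child on the path,
form a move from $p$ on $a$. The step is \emph{closed} if all the ports receive
accepting states. For $p\in Q$ and $R\in\cP$, we define two regular languages of
words over the $\cP$-letters:
\begin{itemize}
\item $W(p,R)$ contains the words that label a sequence of steps from $p$ to a
  state of $R$;
\item $W^F(p,R)$ contains the words that label a sequence of closed steps from
  $p$ to a state of $R\cap F$.
\end{itemize}

\begin{defi}\label{def:gamma}
Let $\Gamma(\cP)$ consist of the sets $P\in\cP$ with the following property. For
every $q\in P$, there is $R\in\cP$ such that the word languages
\[
  W^F(q,R) \qquad\text{and}\qquad W(p,R)\quad(p\in P\setminus\{q\})
\]
form a confusable family.
\end{defi}

Intuitively, the states of $P$ can read paths that look alike, while $q$
fulfils its pending eventuality. The operator $\Gamma$ is monotone, because
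enlarging $\cP$ only adds letters and choices of $R$. It is computable by
Theorem~\ref{thm:henckell}. We show that $\cC$ is its greatest fixpoint.

\subsection{From trees to words}

\begin{lem}\label{lem:complete}
$\cC\subseteq\Gamma(\cC)$.
\end{lem}

\begin{proof}
As $Q$ has finitely many subsets, there is $m$ such that a non-empty set $P$
belongs to $\cC$ as soon as the languages $L_p$, for $p\in P$, contain pairwise
$\equiv_m$-equivalent trees. Define
\[
  \tp(s)=\{p\in Q : s\equiv_m s' \text{ for some } s'\in L_p\}.
\]
The type of a tree is determined by its $\equiv_m$-class, and it belongs to
$\cC$ unless it is empty.

Let $t$ be a tree with an accepting run $\rho$, and let $v\ne\varepsilon$ be a
node, reached by the path $\varepsilon=v_0,\dots,v_j=v$. Every node $u$
satisfies $\rho(u)\in\tp(t_u)$, so all types in $t$ belong to $\cC$. For $i<j$,
call the children of $v_i$ other than $v_{i+1}$ its \emph{side children}. Let
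$\mu_i(R)$ be the number of side children $u$ of $v_i$ with $\tp(t_u)=R$,
truncated at $\kappa$. This gives a word of $\cC$-letters
\[
  w(t,v)=(t(v_0),\mu_0)\cdots(t(v_{j-1}),\mu_{j-1}).
\]

The run $\rho$ provides a step from $\rho(v_i)$ to $\rho(v_{i+1})$ on the $i$-th
letter. Indeed, suppose that there are more than $\kappa$ side children of type
$R$. For each state, select $\theta$ of them that carry this state, or all those
that do if there are fewer. Then extend the selection to exactly $\kappa$
children of type $R$. Dropping the unselected ones does not change any state
count truncated at $\theta$. It follows that
$w(t,v)\in W(\rho(\varepsilon),\tp(t_v))$. If $v$ and all the side children
along the path are accepting, then $w(t,v)\in W^F(\rho(\varepsilon),\tp(t_v))$.

The positions of $w(t,v)$ are the proper ancestors of $v$. Their letters are
defined in $(t,v)$ by \FO formulae that do not depend on $t$. Hence, for each
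$n$, there is $N$ such that $(t,v)\equiv_N(t',v')$ implies $v'\neq\varepsilon$,
$w(t,v)\equiv_n w(t',v')$, and $\tp(t_v)=\tp(t'_{v'})$.

Now take $P\in\cC$, $q\in P$, and $n\in\mathbb N$. Choose pairwise
$\equiv_{N+1}$-equivalent trees $t^p\in L_p$, for $p\in P$, together with
accepting runs. In $t^q$, start at the root and move to the rejecting child for
as long as there is one. This stops, because the run is accepting. Let $v^q$ be
any child of the last node reached. By narrowness, $v^q$ and all the side
children along the path to it are accepting. For $p\ne q$, choose a node $v^p$
with $(t^p,v^p)\equiv_N(t^q,v^q)$. The subtrees at the nodes $v^p$ have a common
type $R\in\cC$. The words $w(t^p,v^p)$ are pairwise $\equiv_n$-equivalent, and
they belong to the languages listed in Definition~\ref{def:gamma}. Some $R$
occurs for infinitely many $n$, and this $R$ shows that the condition for $q$ is
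met.
\end{proof}

\subsection{From words to trees}

\begin{lem}\label{lem:sound}
If $\cP\subseteq\Gamma(\cP)$, then $\cP\subseteq\cC$.
\end{lem}

\begin{proof}
Fix $n$. A \emph{name} is a set $P\in\cP$ equipped with a linear order. For each
name $x$ with underlying set $P$, we construct pairwise $\equiv_n$-equivalent
trees $t^{x,p}\in L_p$, for $p\in P$.

\medskip\noindent\textbf{Blocks.}
Let $q$ be the first state of $x$. Since $P\in\Gamma(\cP)$, there are $R\in\cP$
and pairwise $\equiv_n$-equivalent words $w_p$, for $p\in P$, with
$w_q\in W^F(q,R)$ and $w_p\in W(p,R)$ for $p\ne q$. Fix sequences of steps that
witness these memberships.

The \emph{block} $b^{x,p}$ is the following finite tree. It has a path, called
the \emph{spine}, with one node for each position of $w_p$. The node for a
letter $(a,\mu)$ is labelled $a$ and has the ports prescribed by $\mu$. The last
spine node has one more port, of type $R$, called the \emph{end port}. Ports are
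leaves, labelled by their types. The chosen steps assign a state to every node
of the block. The root receives $p$, and every port receives a state of its
type. In $b^{x,q}$, all the ports receive accepting states.

The blocks of one name are pairwise $\equiv_n$-equivalent. To see this, let
Duplicator follow her strategy for the words on the spines. She answers the
$i$-th port of a given type at a spine node with the $i$-th port of that type at
the matching spine node, and the end port with the end port.

\medskip\noindent\textbf{Gluing.}
Say that $p$ \emph{leaks} to a port of $b^{x,p}$ if all the nodes on the path to
this port, except possibly the root, are rejecting; this includes the port
itself. By narrowness, $p$ leaks to at most one port. The first state $q$ does
not leak. For each $S\in\cP$, consider the partial map from $P$ to $S$ that
sends $p$ to $p'$ when $p$ leaks to a port of type $S$ carrying $p'$. Let
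$x\cdot S$ be the name consisting of $S$ and the order induced by this map. By
Lemma~\ref{lem:order},
\begin{equation}\label{eq:leak}
\begin{gathered}
  \text{if $p$ leaks to a port of type $S$ carrying $p'$, then}\\
  \text{the rank of $p'$ in $x\cdot S$ is smaller than the rank of $p$ in $x$.}
\end{gathered}
\end{equation}
Note that $x\cdot S$ depends only on $x$ and $S$.

To obtain $t^{x,p}$, start from $b^{x,p}$ and replace each port, of type $S$ and
carrying $p'$, by the block $b^{x\cdot S,p'}$. Continue in the same way forever.
The result is a finitely branching leafless tree, and the states of the blocks
form a run on it with $p$ at the root. Every infinite path crosses infinitely
many blocks. If such a path had finitely many accepting nodes, it would
eventually leave each block through the port to which the root state leaks.
By~\eqref{eq:leak}, this would give an infinite decreasing sequence of ranks. So
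$t^{x,p}\in L_p$.

\medskip\noindent\textbf{Equivalence.}
We give a strategy for Duplicator in the $n$-round game on $t^{x,p}$ and
$t^{x,p'}$. Every node has an \emph{address} $(e_1,\dots,e_k,u)$, which lists
the ports crossed on the way from the root, followed by a spine node of the
block reached. Duplicator maintains a partial matching between occurrences of
blocks in the two trees. Matched occurrences have the same name, and for each
matched pair she plays a separate $n$-round game according to a winning
strategy. At first, only the two root blocks are matched.

Suppose that Spoiler picks the address $(e_1,\dots,e_k,u)$, in either tree.
Duplicator submits $e_1$ as Spoiler's move in the game on the root blocks. The
answer is a port $e_1'$ of the same type, so the blocks glued at $e_1$ and
$e_1'$ have the same name. She matches these blocks, unless they are already
matched, and submits $e_2$ in their game. Proceeding in this way, she obtains an
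address $(e_1',\dots,e_k',u')$, which she plays.

Each round adds at most one move to each separate game, so all these games
remain partial isomorphisms. In particular, two ports are equal iff their
answers are, which keeps the matching consistent. Also, $u$ and $u'$ have the
same label, and two chosen addresses agree on their first $i$ entries iff their
answers do. Finally, consider two distinct chosen nodes, and let $c$ and $d$ be
the first entries at which their addresses differ. Both lie in the same block.
The first node is an ancestor of the second iff $c$ is a spine node and an
ancestor of $d$ in this block. The game on the block preserves this property.
Hence $t^{x,p}\equiv_n t^{x,p'}$.
\end{proof}

\subsection{The decision procedure}

\begin{thm}\label{thm:sep}
The family $\cC$ is the greatest fixpoint of $\Gamma$, and it is computable.
Consequently, it is decidable whether the languages of two narrow automata are
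\FO-separable. If they are, a separating sentence can be computed.
\end{thm}

\begin{proof}
Lemmas~\ref{lem:complete} and~\ref{lem:sound} show that $\cC$ is the largest
family $\cP$ with $\cP\subseteq\Gamma(\cP)$. It is obtained by iterating
$\Gamma$ from the family of all non-empty subsets of $Q$. Given two narrow
automata, raise their thresholds to a common value and take their disjoint
union. The two languages are separable iff the pair of initial states is not in
$\cC$. In that case, enumerate the \FO sentences and use Rabin's theorem to
recognise a separator.
\end{proof}

Narrow languages are closed under projection, since an automaton can guess the
erased labels. With Proposition~\ref{prop:phta}, this gives a purely logical
form of the theorem.

\begin{cor}
Given sentences $\exists X_1\cdots\exists X_k\,\varphi$ and
$\exists Y_1\cdots\exists Y_l\,\psi$, where $\varphi$ and $\psi$ are first-order,
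it is decidable whether their tree languages are \FO-separable.
\end{cor}

We can now make Theorem~\ref{thm:source} effective.

\begin{cor}\label{cor:phta}
One can decide in triply exponential time whether an \PHTA $\cA$ recognises an
\FO-definable language. Equivalently, one can decide whether $\cA$ has an
equivalent counter-free visible \PHTA, or an equivalent two-way linear \PHTA.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:phta} to $\cA$ and to its dual, and then apply
Theorem~\ref{thm:sep}. The narrow automaton has exponentially many states in the
size of $\cA$, and its threshold is the maximum of $2$ and the largest grade in
$\cA$. Thus the letters and their steps can be listed in triply exponential
time. All the word languages involved are recognised by the morphism that
records the relations on $Q$ given by sequences of steps and by sequences of
closed steps. Its image has at most $2^{2|Q|^2}$ elements, so
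Theorem~\ref{thm:henckell} takes triply exponential time. It is invoked once in
each of at most $2^{|Q|}$ iterations.
\end{proof}

The next example shows that the test does more than look for a periodic
context.

\begin{exa}
For readability, we use ordered binary trees over $\{a,b\}$ (see
Section~\ref{sec:discussion}). Let $d(v)$ be the number of $a$'s before the
first $b$ on the leftmost path from $v$. Call a tree \emph{valid} if $d$ is
finite everywhere and has the same parity at each $a$-node as at its right
child. Let $E$ and $O$ be the sets of valid trees in which $d(\varepsilon)$ is
even and odd, respectively. Both are recognised by an \PHTA. A context with one
hole, not at the root, produces trees from at most one of $E$ and $O$, and it
preserves invalidity. So contexts act aperiodically on the three classes $E$,
$O$, and `invalid'.

Yet $E$ is not \FO-definable. For $i\in\{0,1\}$, let $t^i$ begin with a leftmost
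path of $2^{n+1}+i$ letters $a$, followed by the tree labelled $b$ everywhere.
The right subtree of the node of this path with $d=j\geq 1$ is a copy of
$t^{j\bmod 2}$. Then $t^0\in E$ and $t^1\in O$. Once all these right subtrees
are regarded as ports of one type, the two blocks differ only in the length of a
long unary path. So the strategy from Lemma~\ref{lem:sound} gives
$t^0\equiv_n t^1$. The confusion between $E$ and $O$ is obtained by assuming it
at the ports, which is the reason for taking a greatest fixpoint.
\end{exa}

\section{From parity automata to narrow automata}\label{sec:parity}

We now fix a parity automaton $\cU$ with states $Q$ and priorities in
$\{0,1,2,3\}$, and we put $K=L(\cU)$. We try to express Pathfinder's winning
strategies by a token system. Priority $2$ is the obstacle, since Pathfinder may
have to tolerate it many times before he reaches priority $3$. We shall see
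that, if $K$ is \FO-definable, he can confine these occurrences to a bounded
number of finite paths, each chosen in advance.

\subsection{Dashes and waits}

Fix a tree, and let $Z$ and $E$ be sets of positions. We define inductively when
a pair $(v,S)$, with $S\subseteq Q$, \emph{dashes to $Z$}. Every pair
$(v,\emptyset)$ does. A pair $(v,S)$ does if there are a child $w$ of $v$ and a
set $S'\subseteq Q$ such that $(w,S')$ dashes to $Z$ and
\begin{equation}\label{eq:dash}
\begin{gathered}
\text{for every $q\in S$ and every move $f$ at $(v,q)$,}\\
\text{$f(w)\in S'$, or $(w',f(w'))\in Z$ for some child $w'$ of $v$.}
\end{gathered}
\end{equation}
Let $\Dash(Z)$ be the set of positions $(v,q)$ such that $(v,\{q\})$ dashes to
$Z$. From such a position, Pathfinder follows a fixed finite path until he can
step into $Z$.

Let $\Wait(E)$ be the set of positions from which Pathfinder can force one of
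the following outcomes:
\begin{itemize}
\item the play reaches $E$, possibly at once, and all earlier positions have
  priority at most $1$;
\item all positions have priority at most $1$, and either Automaton gets stuck
  or priority $1$ occurs infinitely often.
\end{itemize}
Both operators are monotone and \MSO-definable.

The \emph{profile} of a tree $t$ is the set $\{q : t\in L_q\}$. A
\emph{candidate} is a family $Y=(Y_q)_{q\in Q}$ of tree languages such that
$Y_{q_I}\subseteq K$ and membership in each $Y_q$ depends only on the profile.
There are finitely many candidates. They consist of regular languages, and they
can be listed effectively.

Given a candidate, call a position $(v,q)$ of a tree $t$ \emph{bad} if
$t_v\notin Y_q$. Let $T$ be the set of bad positions of priority $3$, and put
\[
  X_0=\emptyset,\qquad X_{i+1}=\Dash\bigl(\Wait(T\cup X_i)\bigr).
\]
These sets increase with $i$. Whether $(v,q)$ belongs to $X_i$ depends only on
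$t_v$ and $q$.

\begin{defi}
A candidate is \emph{bounded} if there is $N\geq 1$ such that, in every tree,
all bad positions belong to $X_N$.
\end{defi}

\begin{lem}\label{lem:certificate}
From a bounded candidate and a bound $N$, one can construct a B\"uchi automaton
for the complement of $K$. If $\cU$ does not use priority $0$, this automaton is
narrow.
\end{lem}

\begin{proof}
We describe a token system. Its annotation specifies sets of positions $T'$,
$X'_1,\dots,X'_N$, and $Z'_0,\dots,Z'_{N-1}$, together with the tokens and
designations below. Write $X_0'=\emptyset$ and $E'_i=T'\cup X'_i$. The
requirements are as follows, for all $i<N$.
\begin{enumerate}
\item All positions in $T'$ have priority $3$, and
  $T'\cup\{(\varepsilon,q_I)\}\subseteq X'_N$.
\item If $(v,q)\in X'_{i+1}$, then a \emph{dash token} $(i,\{q\})$ is present at
  $v$. Each dash token $(i,S)$ at $v$ designates exactly one child $w$ and one
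  set $S'$ that satisfy~\eqref{eq:dash} for $Z=Z'_i$. If $S'\neq\emptyset$, then
  $(i,S')$ is present at $w$ and is the successor of the token.
\item Each position $(v,q)\in Z'_i\setminus E'_i$ has priority at most $1$. It
  designates some positions of $Z_i'$ at the children of $v$, such that every
  move $f$ at $(v,q)$ has a designated position of the form $(w,f(w))$. The
  positions of priority $0$ in $Z'_i\setminus E'_i$ are the \emph{wait tokens}
  of index $i$. The successors of a wait token are the wait tokens of the same
  index that it designates.
\end{enumerate}
Designations are stored in the annotations of the children, so these conditions
are local. If priority $0$ is not used, there are no wait tokens, and the system
is single-threaded. By Lemma~\ref{lem:tokens}, it remains to show that the
system accepts exactly the trees outside $K$.

Suppose that the system accepts $t$. Pathfinder plays as follows from
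$(\varepsilon,q_I)$. At a position of $X'_{i+1}$, he follows the dash tokens
until he can step into $Z'_i$. This takes at least one move and, since chains
are finite, only finitely many. He then follows the designations of item~(3)
until the play is in $E'_i$. If the position reached is in $T'$, he starts again
from $X'_N$. Otherwise, he continues from $X'_i$. Consider an infinite play. If
he starts again infinitely often, then priority $3$ occurs infinitely often.
Otherwise, the play eventually remains in one set $Z'_i\setminus E'_i$. There it
sees priorities at most $1$, and it sees $1$ infinitely often, because chains of
wait tokens are finite. In both cases Pathfinder wins, so $t\notin K$.

Conversely, suppose that $t\notin K$. Then $(\varepsilon,q_I)$ is bad, since
$Y_{q_I}\subseteq K$. Take $T'=T$, $X'_i=X_i$, and $Z'_i=\Wait(T\cup X_i)$.
Item~(1) holds because $N$ is a bound. Place a dash token $(i,S)$ at $v$
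whenever $S\ne\emptyset$ and $(v,S)$ dashes to $Z'_i$, and let it designate the
next pair in a shortest derivation. For item~(3), fix a positional strategy for
Pathfinder that wins the game defining $Z_i'$ from all of $Z'_i$, and designate
the positions to which it can lead in one move. Dash chains are finite because
the derivations get shorter. An infinite chain of wait tokens would be a play
lost by this strategy. So the system accepts $t$.
\end{proof}

\subsection{First-order languages have bounded candidates}

The languages $L_q$ need not be \FO-definable, even when $K$ is. We first
enlarge them to languages that are.

A \emph{truncated run} on a tree is defined like a run, except that it stops at
every non-root node where it assigns a state of priority $3$. It must satisfy
the parity condition on the infinite paths along which it never stops. A
candidate $Y$ is \emph{stable} if $t\in Y_q$ whenever $t$ has a truncated run
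$\rho$ from $q$ such that $t_w\in Y_{\rho(w)}$ at all its stopping nodes $w$.

\begin{lem}\label{lem:candidate}
If $K$ is \FO-definable, then there is a stable candidate that consists of
\FO-definable languages.
\end{lem}

\begin{proof}
A \emph{context} is like a tree, except that it may have leaves, called holes.
There may be infinitely many holes, and the root itself may be one. Let $C[s]$
be the result of putting a copy of $s$ in every hole of $C$. Write $s\sim s'$ if
$C[s]\in K\Leftrightarrow C[s']\in K$ for all contexts $C$. We need three facts.
\begin{enumerate}
\item[(a)] \emph{Replacing the subtrees at an antichain of nodes by trees with
  the same profiles preserves the profile.} Indeed, an accepting run can be
  changed separately inside each replaced subtree, and a path enters at most one
  of them. In particular, trees with the same profile are $\sim$-equivalent.
\item[(b)] \emph{Replacing the subtrees at an antichain by $\sim$-equivalent
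  trees preserves the $\sim$-class.} By~(a), we may assume that all the old and
  new subtrees come from a finite set of representatives of the profiles. Then
  only finitely many pairs $(r,r')$ of an old and a new subtree occur, and we
  perform the replacement one pair at a time. Each step turns $D[r]$ into
  $D[r']$ for some context $D$. These trees are $\sim$-equivalent, since putting
  $D$ in the holes of a context gives a context.
\item[(c)] \emph{Every $\sim$-class is \FO-definable.} Let $K$ be defined with
  quantifier rank $n$. If $s\equiv_n s'$, then $C[s]\equiv_n C[s']$, as
  Duplicator can copy the moves in $C$ and play a separate game in each hole. So
  $\equiv_n$ refines $\sim$.
\end{enumerate}
Let $Y_q$ be the union of the $\sim$-classes that meet $L_q$. The context that
consists of one hole shows that $Y_{q_I}=K$. So $Y$ is a candidate by~(a), and
its languages are \FO-definable by~(c). Finally, let $\rho$ be a truncated run
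on $t$ from $q$, as in the definition of stability. At each stopping node $w$,
replace $t_w$ by a $\sim$-equivalent tree of $L_{\rho(w)}$. The resulting tree
is in $L_q$, and it is $\sim$-equivalent to $t$ by~(b). Hence $t\in Y_q$.
\end{proof}

\begin{lem}\label{lem:bounded}
A stable candidate that consists of \FO-definable languages is bounded.
\end{lem}

\begin{proof}
Fix $q\in Q$. By Proposition~\ref{prop:phta}, the complement of $Y_q$ is
recognised by a narrow automaton $\cB$. Let $B$ be its set of states, $b_I$ its
initial state, and $N=|B|\,|Q|$. We show that $(\varepsilon,q)\in X_N$ in every
tree accepted by $\cB$. The lemma follows by applying this to subtrees and
taking the largest $N$ over all $q$.

\medskip\noindent\textbf{A game on pairs of states.}
Builder and Pathfinder play on $B\times Q$. At a pair $(b,p)$, Builder chooses a
letter $a$ and a non-empty set $D$ of pairs. The set $D$ must be the support of
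a finite multiset whose two projections are moves on $a$, from $b$ and from $p$
respectively. Builder loses if he has no such choice. Pathfinder then picks
$(b',p')\in D$. If $\Omega(p')=3$, the play stops, and Builder wins iff
$L_{b'}(\cB)\cap Y_{p'}\ne\emptyset$. Otherwise, the play continues from
$(b',p')$. Builder wins an infinite play iff both of its components satisfy
their acceptance conditions.

Suppose that Builder had a winning strategy from $(b_I,q)$. Unfold it, and at
each stop insert a tree from $L_{b'}(\cB)\cap Y_{p'}$. The resulting tree is
accepted by $\cB$, and it belongs to $Y_q$ by stability. This is impossible, so
Pathfinder wins. The game is finite and his objective is a Rabin condition, so
he has a positional winning strategy $\sigma$.

Call a pair \emph{live} if some play from $(b_I,q)$ that follows $\sigma$ visits
it without stopping there. For a live pair $\pi$, let $r(\pi)\in\{1,\dots,N\}$
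be the number of pairs that can be visited in this way from $\pi$, including
$\pi$ itself. We claim the following.
\begin{quote}
$(*)$ Suppose that a play following $\sigma$ leads from a live pair $\pi$ to a
pair $\pi'$ of $\cU$-priority $2$, and that one of its moves enters a pair whose
$\cB$-state is accepting. Then $r(\pi')<r(\pi)$.
\end{quote}
Indeed, every pair that can be visited from $\pi'$ can be visited from $\pi$. If
$\pi$ were among them, Builder could repeat the resulting cycle forever and
defeat $\sigma$.

\medskip\noindent\textbf{Playing on a tree.}
Let $\beta$ be an accepting run of $\cB$ from $b_I$ on a tree $t$. Pathfinder
can follow $\sigma$ in the acceptance game of $\cU$ on $t$, by identifying a
position $(v,p)$ with the pair $(\beta(v),p)$. A move $f$ at $(v,p)$ gives the
letter $t(v)$ and the set of pairs $(\beta(w),f(w))$, and he goes to a child
whose pair is selected by $\sigma$. If the play on pairs stops at a position
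$(w,p')$, then $L_{\beta(w)}(\cB)$ is disjoint from $Y_{p'}$, because $\sigma$
is winning. Since $t_w\in L_{\beta(w)}(\cB)$, we get $(w,p')\in T$.

We prove by induction on $i$ that $(v,p)\in X_i$ whenever $\pi=(\beta(v),p)$ is
live and $r(\pi)\le i$. The case $i=0$ is vacuous. Let $i\geq 1$ and
$Z=\Wait(T\cup X_{i-1})$.

First, suppose that a play following $\sigma$ from $(v,p)$, which has not yet
stopped, moves to a position $(w,p')$ where $\Omega(p')=3$ or $\beta(w)$ is
accepting. We check that $(w,p')\in Z$. Pathfinder keeps following $\sigma$
until the current position has priority at least $2$, which may be at once. If
that priority is $3$, the position is in $T$. If it is $2$, then $\beta(w)$ is
accepting, and the position is in $X_{i-1}$ by $(*)$ and the inductive
hypothesis. If the play is infinite and no such position occurs, then its
$\cB$-component is accepting, since $\beta$ is. As $\sigma$ is winning, priority
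$1$ occurs infinitely often.

Next, let $v=v_0,v_1,\dots,v_j$ be the path obtained by moving to the
$\beta$-rejecting child for as long as there is one. Put $S_0=\{p\}$. For $l<j$,
let $S_{l+1}$ consist of the states $p'$ of priority at most $2$ such that
$\sigma$ can lead in one move from a position of $\{v_l\}\times S_l$ to
$(v_{l+1},p')$. Let $v_{j+1}$ be any child of $v_j$, and put
$S_{j+1}=\emptyset$.

Consider any move $f$ at a position of $\{v_l\}\times S_l$, with $l\le j$, and
let $w$ be the child chosen by $\sigma$. If $\Omega(f(w))=3$ or $\beta(w)$ is
accepting, then $(w,f(w))\in Z$, as we have just seen. Otherwise, narrowness
gives $l<j$ and $w=v_{l+1}$, and so $f(w)\in S_{l+1}$. Thus~\eqref{eq:dash}
holds at every $l\le j$. Hence $(v,\{p\})$ dashes to $Z$, that is,
$(v,p)\in X_i$. Taking $(v,p)=(\varepsilon,q)$ and $i=N$ finishes the proof.
\end{proof}

\subsection{The decision procedure}

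\begin{lem}\label{lem:decide}
It is decidable whether a candidate is bounded. If it is, a bound can be
computed.
\end{lem}

\begin{proof}
Encode a tree by ordering each set of siblings and passing to the
first-child/next-sibling representation. Then attach to each node $v$ one new
leaf for every position $(v,q)$. Use a constant for the root, and unary
predicates for the letters, the states, and the kinds of nodes. The encodings
form an \MSO-definable class of tree structures; in particular, finite branching
says that every chain of next siblings ends. The bad positions and the operators
$\Dash$ and $\Wait$ are \MSO-definable in the encoding, and they do not depend
on the chosen orders.

Let $\Psi(X)$ be the set of all positions if $X$ contains all bad positions, and
$\Dash(\Wait(T\cup X))$ otherwise. This operator is monotone and is defined by
an \MSO formula $\psi_0(X,x)$. It is therefore also defined by
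$\exists X'\,(X'\subseteq X\wedge\psi_0(X',x))$, which is positive in $X$. Let
$\psi$ be the conjunction of this formula with the sentence that defines the
encodings.

In an encoding, the stages $\psi^i$ equal $X_i$ up to and including the first
stage that contains all bad positions. The next stage contains every position.
So if the candidate is bounded, then so is $\psi$. We test the latter property
with Theorem~\ref{thm:bow}, and answer negatively if it fails.

Otherwise, we use Rabin's theorem to search for $N\geq1$ such that
$\psi^N=\psi^{N+1}$ in all encodings. Suppose that $X_N$ misses a bad position
in some tree. Then $X_{N+1}=\psi^{N+1}=\psi^N=X_N$ in that tree, so every later
stage misses it too. Hence the candidate is bounded iff $N$ is a bound for it,
and this is again decided by Rabin's theorem.
\end{proof}

\begin{prop}\label{prop:narrowing}
There is an algorithm that, given a parity automaton $\cU$ with priorities in
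$\{0,1,2,3\}$, either correctly reports that $L(\cU)$ is not \FO-definable, or
returns a B\"uchi automaton for the complement of $L(\cU)$. If $\cU$ does not
use priority $0$, the returned automaton is narrow.
\end{prop}

\begin{proof}
Test every candidate with Lemma~\ref{lem:decide}. If one is bounded, apply
Lemma~\ref{lem:certificate}. If none is, then $L(\cU)$ is not \FO-definable, by
Lemmas~\ref{lem:candidate} and~\ref{lem:bounded}.
\end{proof}

We arrive at the main result.

\begin{thm}\label{thm:main}
It is decidable whether a nondeterministic parity tree automaton with priorities
in $\{0,1,2,3\}$ recognises an \FO-definable language. If it does, a defining
sentence can be computed.
\end{thm}

\begin{proof}
Let $K$ be the language of the automaton. Apply
Proposition~\ref{prop:narrowing} three times, each time to the previous output.
If a report is issued, then $K$ or its complement is not \FO-definable, and so
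neither is. Otherwise, we obtain in turn a B\"uchi automaton for the complement
of $K$, a narrow automaton for $K$, and a narrow automaton for the complement of
$K$. Apply Theorem~\ref{thm:sep} to the last two.
\end{proof}

\begin{cor}\label{cor:classes}
\FO definability is decidable for languages given by a \GTA, by the complement
of a \GTA (an alternating coB\"uchi automaton), or by a \WMSO sentence.
\end{cor}

\begin{proof}
The first two cases follow from Proposition~\ref{prop:phta} and
Theorem~\ref{thm:main}. Over finitely branching trees, \WMSO sentences translate
into weak alternating automata~\cite{CFVZ20}. These become B\"uchi automata by
the breakpoint construction, as in Proposition~\ref{prop:phta}.
\end{proof}

\begin{cor}\label{cor:weak}
\FO definability of arbitrary regular tree languages is Turing reducible to
their \WMSO definability.
\end{cor}

\begin{proof}
A language that is not \WMSO-definable is not \FO-definable. For a language that
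is, find a defining \WMSO sentence by enumeration and apply
Corollary~\ref{cor:classes}.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that membership in the two automaton classes of~\cite{BDMMP26a} is
decidable, up to language equivalence, for a range of specifications that
extends beyond the B\"uchi and coB\"uchi languages. We close with the scope of
the result and its limits.

\paragraph{Other kinds of trees.}
Ordered binary trees, with predicates for left and right children, can be
represented by recording the direction of each node in its label. Trees that may
have leaves can be represented by attaching to every leaf an infinite path
labelled with a fresh letter. In both cases, the representations form an
\FO-definable class, \FO sentences translate in both directions, and automata
translate within the priorities $\{0,1,2,3\}$. So Theorem~\ref{thm:main} also
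holds for Rabin's infinite binary trees, and for definability in the class of
all finitely branching trees, finite and infinite together.

\paragraph{More than four priorities.}
The statement one would most like to have is Theorem~\ref{thm:main} for all
parity automata, and we have not proved it. Section~\ref{sec:sep} does not
depend on the number of priorities, but Section~\ref{sec:parity} does. With a
priority $4$, one would need an outer iteration for that priority, and an inner
one for priority $2$ relative to the outer stages. We do not know how to choose
\FO-definable versions of these stages from a computable finite list, as
Lemma~\ref{lem:candidate} does for the languages $L_q$. By
Corollary~\ref{cor:weak}, a decision procedure for \WMSO definability would
close the gap. That problem is open in general, as is the related parity index
problem~\cite{CL08,IL25}.

\paragraph{Finite trees.}
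Our results do not decide definability \emph{among finite trees}. A sentence
that is correct on finite trees may behave arbitrarily on infinite ones, so the
two problems are different. Moreover, the witnesses built in
Lemma~\ref{lem:sound} nest their blocks forever, and cutting them off can expose
a difference that \FO detects. This version of Thomas's question remains open.

\paragraph{Complexity.}
We do not know whether the bound in Corollary~\ref{cor:phta} is tight. For
Theorem~\ref{thm:main} we claim only decidability, since the proof calls a
boundedness test for \MSO formulae. A direct analysis of the operators $\Dash$
and $\Wait$ would be the natural way to obtain an explicit bound.

\end{document}
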